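\documentclass[12pt]{article}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amsfonts,amsthm,amssymb,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{rmk}[prop]{Remark}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\C{\mathbb C}
\def\T{\mathbb T}
\def\P{\mathbb P}
\def\E{\mathbb E}
\def\N{\mathcal N}
\def\q{\mathfrak q}
\def\eps{\epsilon}
\def\tr{\operatorname{tr}}
\def\supp{\operatorname{supp}}
\def\Ran{\operatorname{Ran}}
\def\spec{\operatorname{spec}}

\begin{document}
\title{The Lifshitz constant at the edge of a spectral gap}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Lifshitz predicted in the 1960s that the density of states of a disordered crystal near a band edge is governed by the probability of the smallest region free of impurities which can hold a state of the given energy. At the bottom of the spectrum, path integral methods confirm this prediction together with the value of the constant. At the internal edges of periodic Schr\"odinger operators with an alloy-type perturbation, the known asymptotics, due to Klopp, are doubly logarithmic. We find the logarithmic asymptotics, with the exact constant, at every non-degenerate edge and in every dimension. Several valleys and touching bands are allowed.

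The main step is a large deviation bound for the least eigenvalue of a sum of independent positive semidefinite matrices, which is proved by exposing the impurities in two rounds. It also applies to degenerate edges, where it reduces the tail, up to logarithms, to a deterministic extremal problem.
\end{abstract}

\section{Introduction}

\paragraph{A crystal with impurities} Let $d \geq 1$, and let $H_0 = -\Delta + W$ act on $L_2(\R^d)$, where $W$ is real, bounded and $\Z^d$-periodic. Let $u \geq 0$ be a bounded function of compact support which exceeds a positive constant on some ball. Set $u_j = u(\cdot - j)$ and $U = \sum_{j \in \Z^d} u_j$. We study the operator
\begin{equation}\label{eq:defH}
H_\omega = H_0 + \sum_{j \in \Z^d} \omega_j u_j~,
\end{equation}
where $\omega_j \in [0,1]$ are independent and identically distributed. Let $\Lambda(t) = -\log \P\{\omega_0 \leq t\}$. We assume that
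\begin{equation}\label{eq:law}
\text{either} \quad 0 < \P\{\omega_0 = 0\} < 1 \quad \text{or} \quad \lim_{t \to +0} \frac{\Lambda(t)}{\log(1/t)} = \kappa \in (0,\infty)~.
\end{equation}
The Bernoulli and the uniform distributions are the basic examples. We also assume that the energy $0$ is the edge of a gap which is not closed by the impurities: for some $g > 0$,
\begin{equation}\label{eq:gap}
0 \in \spec H_0~, \qquad (-g, 0) \cap \spec (H_0 + tU) = \varnothing \quad (0 \leq t \leq 1)~.
\end{equation}
When the support of the distribution of $\omega_0$ is $[0,1]$, this says exactly that $0$ is the lower end of a band of the almost sure spectrum.

The integrated density of states is $\N(\lambda) = \E \tr \chi \mathbf 1_{(-\infty,\lambda]}(H_\omega) \chi$, where $\chi$ is the indicator of the unit cube; see \cite{PF}. We are interested in the tail
\[ \nu(\eps) = \N(\eps) - \N(-0)~, \quad \eps \to +0~. \]
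According to Lifshitz \cite{Lif}, $\nu(\eps)$ should be, to logarithmic accuracy, the probability that the impurities are absent from a region just large enough to carry a state of energy $\eps$.

To describe this region we need the effective mass approximation \cite{LK}. Let $H_0(k) = (-i\nabla + k)^2 + W$ be the Floquet operators on $L_2(\R^d/\Z^d)$, let $E(k)$ be the lowest non-negative eigenvalue of $H_0(k)$, and let $Z \subset \R^d/2\pi\Z^d$ be the zero set of $E$. The edge is called {\em non-degenerate} if $Z$ is finite and $E(k) \geq c \operatorname{dist}^2(k, Z)$. This holds at every edge for $d = 1$ and at the bottom of the spectrum for every $d$, and it is expected to be the generic situation; see \cite{Kuch}.

Let $z \in Z$ and $m_z = \dim \ker H_0(z)$. For $k$ near $z$, analytic perturbation theory provides isometries $v_z(k): \C^{m_z} \to L_2(\R^d/\Z^d)$ onto the spectral subspace of the $m_z$ eigenvalues close to zero. They are real-analytic in $k$ with values in the Sobolev space $H^2$, and
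\[ H_0(k) v_z(k) = v_z(k) h_z(k) \]
for some Hermitian matrices $h_z(k)$. Since $h_z(k) \geq 0$ and $h_z(z) = 0$, we have
\begin{equation}\label{eq:Q}
h_z(z + \xi) = Q_z(\xi) + O(|\xi|^3)~,
\end{equation}
where $Q_z \geq 0$ is a quadratic form with matrix coefficients, unique up to conjugation by a constant unitary matrix. Define the Faber--Krahn constant of the edge by
\begin{equation}\label{eq:mu}
\mu = \inf \left\{ |\supp \varphi|^{\frac 2d} \, \langle \varphi, Q_z(-i\nabla) \varphi \rangle \, \middle| \, z \in Z~, \,\, \varphi \in C_c^\infty(\R^d \to \C^{m_z})~, \,\, \|\varphi\| = 1 \right\}~.
\end{equation}
At a non-degenerate edge $Q_z(\xi) \geq c|\xi|^2$, and therefore $\mu > 0$.

\paragraph{The main result} We prove that the prediction of Lifshitz is exact.

\begin{thm}\label{thm:main} Assume (\ref{eq:law}) and (\ref{eq:gap}). If the edge is non-degenerate, then
\begin{equation}\label{eq:main}
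\log \nu(\eps) = -(1 + o(1)) \, \mu^{\frac d2} \, \eps^{-\frac d2} \, \Lambda(\eps)~, \quad \eps \to +0~.
\end{equation}
\end{thm}

\begin{rmk} Suppose that a single band reaches the edge, i.e.\ that $m_z = 1$ for all $z$. Then the Faber--Krahn inequality shows that the optimal region is an ellipsoid, and
\[ \mu^{\frac d2} = |B| \, \lambda_B^{\frac d2} \, \min_{z \in Z} \sqrt{\det \tfrac12 E''(z)}~, \]
where $\lambda_B$ is the lowest Dirichlet eigenvalue of $-\Delta$ in the unit ball $B$. Thus the tail is determined by the heaviest valley, and nothing is gained from interference between valleys.
\end{rmk}

For an arbitrary edge we obtain a less precise form of the same principle. For a finite $S \subset \Z^d$ let $H[S] = H_0 + \sum_{j \notin S} u_j$, and let
\[ M(\eps) = \min \left\{ |S| \, \middle| \, \spec H[S] \cap [0,\eps] \neq \varnothing \right\} \]
be the least number of impurities which have to be removed to create a state in $[0, \eps]$.

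\begin{thm}\label{thm:general} Assume (\ref{eq:law}) and (\ref{eq:gap}). There exist $C, c > 0$ such that, for small $\eps > 0$,
\[ c \, M\big(\eps \log^C \tfrac1\eps\big) - C \leq -\log \nu(\eps) \leq C \big(M(\tfrac\eps2) + 1\big) \log \tfrac1\eps~. \]
In particular, for $\alpha > 0$, one has $-\log\nu(\eps) = \eps^{-\alpha + o(1)}$ if and only if $M(\eps) = \eps^{-\alpha + o(1)}$.
\end{thm}

At the bottom of the spectrum, asymptotics as precise as (\ref{eq:main}) were established for Poisson potentials by Pastur \cite{Pastur} and Nakao \cite{Nakao}, on the basis of the work of Donsker and Varadhan \cite{DV}. Another route is the enlargement of obstacles, due to Sznitman \cite{Szn}. For lattice models, see Antal \cite{Antal} and Biskup and K\"onig \cite{BK}. These arguments concern the ground state or the long time behaviour of $e^{-tH_\omega}$, and they use the positivity of the heat kernel. They do not give access to an edge in the interior of the spectrum.

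Dirichlet--Neumann bracketing \cite{KMar,KS} is also tied to the bottom of the spectrum, with two exceptions: the gaps created in lattice models by a gap in the distribution of the potential (Mezincescu \cite{Mez1}, Simon \cite{Simon}), and dimension one (Mezincescu \cite{Mez2}).

The work closest to ours is that of Klopp \cite{Klopp}. He proved that at an internal edge of (\ref{eq:defH})
\begin{equation}\label{eq:klopp}
\lim_{\eps \to +0} \frac{\log |\log \nu(\eps)|}{\log \eps} = -\frac d2
\end{equation}
holds if and only if the edge is non-degenerate (in \cite{Klopp}, the condition is phrased in terms of the density of states of $H_0$). The relation (\ref{eq:klopp}) determines $\log \nu(\eps)$ up to a factor $\eps^{o(1)}$, which Theorem~\ref{thm:main} replaces with $1 + o(1)$. We are not aware of an earlier result identifying the constant at an internal edge of (\ref{eq:defH}). We take from \cite{Klopp} the use of periodic approximations and the reduction to the Bloch waves near the edge.

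Degenerate edges were analysed for $d = 2$ by Klopp and Wolff \cite{KW}, who expressed the exponent in terms of Newton polygons. Seelmann and T\"aufer \cite{ST} combined unique continuation with large deviations to prove localisation at arbitrary edges, without determining the tail. We refer to \cite{KMet} for a survey.

\paragraph{A sum of random matrices} The difficult half of (\ref{eq:main}) is the upper bound on $\nu$. It is easy to bound the probability that a given trial function has small energy, but there are far too many trial functions for a union bound. The following finite-dimensional statement removes this obstacle. It uses no geometry and no positivity of matrix entries.

\begin{thm}\label{thm:prob} Let $K, A_1, \dots, A_J$ be positive semidefinite $n \times n$ matrices such that
\[ \tr A_j \leq r~, \qquad b \leq \sum_j A_j \leq 1 \]
for some $r, b > 0$. Let $\omega_j \in [0,1]$ be independent and identically distributed, with $\P\{\omega_1 = 1\} \geq q$ for some $q \in (0,1)$. Let $0 < \sigma \leq 1$ and $0 < \eps < \sigma q b/2$. Suppose that an integer $m \geq 1$ and $\delta > 0$ satisfy
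\begin{equation}\label{eq:spread}
\sum_{j \notin S} \langle f, A_j f \rangle \geq \delta \quad \text{whenever} \quad \|f\| = 1~, \,\, \langle f, K f\rangle \leq \eps~, \,\, |S| \leq m~.
\end{equation}
Then for every $y > 0$
\begin{equation}\label{eq:prob}
\P \Big\{ \lambda_{\min} \Big( K + \sigma \sum_j \omega_j A_j \Big) \leq \eps \Big\} \leq \exp \left\{ \frac{9n}{\eps} \, e^{-\frac{qb}{8r}} \right\} \left[ \frac{\E e^{-y \omega_1}}{1 - q} \, \exp \frac{16 \eps y}{\sigma q b \delta} \right]^m~.
\end{equation}
\end{thm}

In our application $r$ is small, since few states of $H_0$ lie near the edge, and the first factor in (\ref{eq:prob}) tends to one. The second factor is essentially the probability that $m$ given impurities are absent.

In the proof, we first expose a small fraction $q$ of the impurities. They confine all the candidates for the ground state to a subspace of small dimension. A net in this subspace is then tested against the remaining impurities. Exposure in two rounds (``sprinkling'') is a classical device in the theory of random graphs, and the use of a random sample to limit the number of candidates is akin to the count of small cuts by Karger and Stein \cite{KSt}. The dimension is controlled by applying the matrix Chernoff inequality of Tropp \cite{Tropp} to exterior powers; related bounds on sums of extreme eigenvalues were obtained by Huang \cite{Huang}.

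\paragraph{Open questions} Theorem~\ref{thm:general} does not evaluate $M(\eps)$, and we have not been able to do so for general degenerate edges. We expect that in every dimension $1/M(\eps)$ agrees, up to a factor $\eps^{o(1)}$, with the largest volume of a convex subset of $\{k \mid E(k) \leq \eps\}$.

When bands touch at the edge, (\ref{eq:mu}) is a shape optimisation problem for an elliptic system, to which symmetrisation does not apply. What is the optimal shape? One may also ask whether the medium, conditioned to have a state near the edge, contains a clearing of approximately this shape.

\section{From the edge of a gap to the bottom of a matrix}

In this section we pass from $\R^d$ to a torus, and then to the Bloch waves with energies near the edge. Non-degeneracy is not assumed. Throughout the paper, $C, c > 0$ denote constants which depend only on the model and may change from line to line.

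We use two standard facts, both contained in \cite[Chapter XIII]{RS}. The first is unique continuation: a solution $\psi \in H^2_{\mathrm{loc}}(\R^d)$ of $H_0 \psi = 0$ which vanishes on a ball vanishes identically. The second is the theorem of Thomas: the spectrum of $H_0$ is absolutely continuous.

\subsection{Passing to a torus}

For a large integer $L$, let $\T_L = (\R/L\Z)^d$. We keep the notation $u_j$ for the periodised functions, $j \in (\Z/L\Z)^d$, and define $H_0$, $H_\omega$ and $H[S]$ on $\T_L$ by the same formul\ae. On $\T_L$, the operator $H_0$ is the direct sum of $H_0(k)$ over $k \in \Gamma_L = \frac{2\pi}{L}\Z^d / 2\pi \Z^d$. By (\ref{eq:gap}) and continuity, the number $n_0$ of negative eigenvalues of $H_0(k) + tU$ does not depend on $k$ or on $t \in [0,1]$.

\begin{lemma}\label{l:basic} Let $H = H_0 + V$ act on $\R^d$ or on $\T_L$, where $0 \leq V \leq U$.
\begin{enumerate}
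\item[(a)] On $\R^d$, for any $\lambda \in \spec H \cap [-g, 1]$ and $L \geq 1$ there is $f \neq 0$, supported in a cube of side $L/2$, such that $\|(H - \lambda) f\| \leq C L^{-1} \|f\|$.
\item[(b)] $H$ has no spectrum in $(-g, 0)$. On $\T_L$, it has exactly $n_0 L^d$ negative eigenvalues; hence its lowest non-negative eigenvalue is a non-decreasing function of $V$.
\item[(c)] If $\lambda > 0$ and $\|Hf\|^2 + (g - \lambda) \langle f, Hf \rangle < g \lambda \|f\|^2$ for some $f$, then $\spec H$ meets $[0, \lambda]$.
\end{enumerate}
\end{lemma}

\begin{proof} (a) Take a unit vector $f$ with $\|(H - \lambda) f\| \leq 1/L$; then $\|\nabla f\| \leq C$. Let $\sum_i \chi_i^2 = 1$ be a fixed smooth periodic partition of unity, dilated so that each $\chi_i$ is supported in a cube of side $L/2$. Then
\[ \sum_i \|(H - \lambda) \chi_i f\|^2 \leq C L^{-2} = C L^{-2} \sum_i \|\chi_i f\|^2~, \]
so one of the functions $\chi_i f$ is as required.

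(b) On $\T_L$, both $H_0$ and $H_0 + U$ have $n_0 L^d$ eigenvalues in $(-\infty, -g]$, and all their other eigenvalues are non-negative. By the min-max principle, the same is true of $H$. On $\R^d$, the function from (a) can be transplanted to $\T_L$ together with the potential on its support. Hence any $\lambda \in \spec H \cap [-g,1]$ is within $C/L$ of the complement of $(-g,0)$, and we let $L \to \infty$.

(c) The assumption reads $\langle (H + g) f, (H - \lambda) f \rangle < 0$. Thus $\spec H$ meets $(-g, \lambda)$, and (b) applies.
\end{proof}

From now on, the size of the torus is tied to the energy. We set
\[ L = \lceil \eps^{-d-6} \rceil~, \qquad \pi(\lambda) = \P \left\{ \text{$H_\omega$ on $\T_L$ has an eigenvalue in $[0,\lambda]$} \right\}~. \]
The next lemma is a version of the periodic approximation of \cite{Klopp}. We cannot afford to change the energy by a constant factor, so we include a proof. It uses finite propagation speed, in the manner of \cite{CGT}.

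\begin{lemma}\label{l:torus} For small $\eps > 0$,
\[ L^{-d} \pi(\eps - \eps^2) - \exp\{-\eps^{-\frac d2 - 1}\} \leq \nu(\eps) \leq C \pi(\eps + \eps^2) + \exp\{-\eps^{-\frac d2 - 1}\}~. \]
\end{lemma}

\begin{proof} Let $L$ be arbitrary and large for the moment. Denote by $\N_L(\lambda)$ the expected number of eigenvalues of $H_\omega$ on $\T_L$ in $(-\infty, \lambda]$, divided by $L^d$. Let $a = \|W\|_\infty + g + 1$. Comparison with $-\Delta$ gives $\N(\lambda), \N_L(\lambda) \leq C (\lambda + a)_+^{d/2}$; on the torus, this holds for each $\omega$ before the expectation is taken.

Fix an even probability density $\zeta(s) \leq C e^{-\sqrt{|s|}}$ with Fourier transform supported in $[-1,1]$; it exists by \cite{Ing}. Let $T = L/4$, and let $F$ be the convolution of $\mathbf 1_{[-s_0, s_0]}$ with $T \zeta(T \cdot)$. Then
\[ \chi F(\sqrt{H_\omega + a}) \chi = \frac1{2\pi} \int_{-T}^T \hat F(t) \, \chi \cos(t \sqrt{H_\omega + a}) \chi \, dt~. \]
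By finite propagation speed, this operator depends only on the potential within distance $T$ of the unit cube. It therefore has the same distribution on $\R^d$ and on $\T_L$, whence
\[ \int F(\sqrt{\lambda + a}) \, d\N(\lambda) = \int F(\sqrt{\lambda + a}) \, d\N_L(\lambda)~. \]
Moreover, $0 \leq F \leq 1$, and $|F(s) - \mathbf 1_{[-s_0,s_0]}(s)| \leq C \exp\{-\frac12 \sqrt{T|s - s_0|}\}$ for $s \geq 0$. Given $-g \leq \lambda < \lambda' \leq 1$, take $s_0$ half-way between $\sqrt{\lambda + a}$ and $\sqrt{\lambda' + a}$. We obtain
\[ \N(\lambda) \leq \N_L(\lambda') + C e^{-c\sqrt{L(\lambda' - \lambda)}}~, \qquad \N_L(\lambda) \leq \N(\lambda') + C e^{-c\sqrt{L(\lambda' - \lambda)}}~. \]
Since $\N_L = n_0$ on $(-g,0)$, letting $L \to \infty$ shows that $\N(-0) = n_0$. Now take $L = \lceil \eps^{-d-6} \rceil$ and $\lambda' - \lambda = \eps^2$, and note that $L^{-d} \pi(\lambda) \leq \N_L(\lambda) - n_0 \leq C \pi(\lambda)$ for $0 \leq \lambda \leq 1$.
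\end{proof}

\subsection{The Bloch waves near the edge}

Let $\Pi = \mathbf 1_{[0,\tau]}(H_0)$ be the spectral projection on $\T_L$.

\begin{lemma}\label{l:low} There exist $\gamma, c_0, \tau_0 > 0$ such that, for $1/L \leq \tau \leq \tau_0$:
\begin{enumerate}
\item[(a)] $\operatorname{rank} \Pi \leq C L^d \tau^\gamma$;
\item[(b)] $\Pi U \Pi \geq c_0 \Pi$;
\item[(c)] if $0 \leq V \leq U$ and $H_0 + V$ has an eigenvalue in $[0,\lambda]$, where $\lambda < \tau/2$, then the compression of $H_0 + \frac{\tau}{4\|U\|_\infty} V$ to $\Ran \Pi$ has an eigenvalue $\leq \lambda$.
\end{enumerate}
\end{lemma}

\begin{proof} (a) Near a point $z \in Z$, the function $\det h_z(k)$ is real-analytic, and $0 \leq \det h_z(k) \leq C E(k)$. It does not vanish identically, as otherwise $0$ would be an eigenvalue of $H_0$ on $\R^d$. Locally, the measure of the sublevel sets of a non-zero analytic function decays as a power of the level. Since $Z$ is compact, it follows that $|\{k \mid E(k) \leq t\}| \leq C t^\gamma$ for some $\gamma > 0$. The function $E$ is Lipschitz, so
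\[ \#\{k \in \Gamma_L \mid E(k) \leq \tau\} \leq C L^d (\tau + C/L)^\gamma~. \]
Each such $k$ contributes a bounded amount to the rank.

(b) The operator $U$ respects the Floquet decomposition. If the claim fails, there are $k_i$ and unit vectors $w_i$ with $\|H_0(k_i) w_i\| \to 0$ and $\langle w_i, U w_i \rangle \to 0$. They are bounded in $H^2$. Along a subsequence, $k_i \to k$ and $w_i \to w \neq 0$ in $L_2$. Then $\psi = e^{ik\cdot x} w$ solves $H_0 \psi = 0$ and $u\psi = 0$, contradicting unique continuation.

(c) Let $s = \tau/(2\|U\|_\infty)$; we may assume that $s \leq 1$. The eigenfunctions of $H_0 + V$ with eigenvalues $\leq \lambda$ span a space of dimension greater than $n_0 L^d$. It contains a unit vector $f$ orthogonal to the negative spectral subspace of $H_0$. Write $f_1 = \Pi f$ and $f_2 = f - f_1$. Since $\langle f, Vf \rangle \geq \frac12 \langle f_1, V f_1 \rangle - \langle f_2, V f_2 \rangle$ and $\langle f_2, H_0 f_2\rangle \geq \tau \|f_2\|^2$,
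\[ \lambda \geq \langle f, (H_0 + sV) f \rangle \geq \langle f_1, (H_0 + \tfrac s2 V) f_1 \rangle + \tfrac\tau2 \|f_2\|^2~. \]
As $\tau/2 > \lambda$, we have $f_1 \neq 0$, and the first term on the right is at most $\lambda \|f_1\|^2$.
\end{proof}

\section{Proof of the main results}

\subsection{Estimates on the tail}

Here we derive Theorems~\ref{thm:main} and \ref{thm:general} from Theorem~\ref{thm:prob} and the deterministic Proposition~\ref{p:clearing}. These two statements are proved in Sections~\ref{s:prob} and \ref{s:clearing}, respectively.

Fix $\tau = (\log \frac1\eps)^{-2/\gamma}$. Call a pair $(m, \delta)$, where $m \geq 1$ is an integer and $\delta > 0$, {\em admissible} if on $\T_L$
\begin{equation}\label{eq:adm}
\sum_{j \notin S} \langle f, u_j f \rangle \geq \delta \quad \text{whenever} \quad f \in \Ran\Pi~, \,\, \|f\| = 1~, \,\, \langle f, H_0 f \rangle \leq \eps + \eps^2~, \,\, |S| \leq m~.
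\end{equation}

\begin{prop}\label{p:clearing}
(a) At every edge, $\limsup_{\eps \to +0} \eps^{d/2} M(\eps) \leq \mu^{d/2} < \infty$.

(b) If the edge is non-degenerate and $0 < \alpha < \mu^{d/2}$, there exists $\delta > 0$ such that $(\lfloor \alpha \eps^{-d/2} \rfloor, \delta)$ is admissible for all small $\eps$.
\end{prop}

\paragraph{Lower bound} Fix $\eta \in (0,1)$, and choose $S$ of cardinality $M((1-\eta)\eps)$ such that $H[S]$ has spectrum in $[0, (1-\eta)\eps]$. Transplant the function from Lemma~\ref{l:basic}(a) to $\T_L$. This gives a set $S'$, $|S'| \leq |S|$, such that $H[S']$ on $\T_L$ has an eigenvalue in $[0, (1-\eta)\eps + C/L]$.

If $\omega_j \leq \eta\eps/(2\|U\|_\infty)$ for all $j \in S'$, then $H_\omega \leq H[S'] + \eta\eps/2$. In this case the eigenvalue of $H_\omega$ with index $n_0L^d + 1$ lies in $[0, \eps - \eps^2]$. By (\ref{eq:law}), $\Lambda(t\eps)/\Lambda(\eps) \to 1$ for fixed $t > 0$, and so
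\[ \pi(\eps - \eps^2) \geq \exp\{-(1 + o(1)) M((1-\eta)\eps) \Lambda(\eps)\}~. \]
By Proposition~\ref{p:clearing}(a), the exponent is $O(\eps^{-d/2} \log\frac1\eps)$. The error term in Lemma~\ref{l:torus} is therefore negligible, and
\begin{equation}\label{eq:lower}
-\log \nu(\eps) \leq (1 + o(1)) M((1 - \eta)\eps) \Lambda(\eps) + C \log \tfrac1\eps~.
\end{equation}

\paragraph{Upper bound} Fix $\rho \in (0,1]$ such that $\P\{\omega_0 \geq \rho\} > 0$, and let $\tilde\omega_j = \min(\omega_j/\rho, 1)$. Fix also $0 < q < \P\{\omega_0 \geq \rho\}$. Given an admissible pair $(m,\delta)$, we apply Theorem~\ref{thm:prob} on $\Ran \Pi$ to the variables $\tilde\omega_j$, with
\[ K = H_0~, \quad A_j = \frac{\Pi u_j \Pi}{\|U\|_\infty}~, \quad b = \frac{c_0}{\|U\|_\infty}~, \quad \sigma = \frac{\rho\tau}{4}~, \quad y = \frac{\delta \tau}{\eps \log\frac1\eps}~, \]
and with $\eps + \eps^2$ and $\delta/\|U\|_\infty$ in place of $\eps$ and $\delta$. The bound $\sum A_j \geq b$ is Lemma~\ref{l:low}(b). By Lemma~\ref{l:low}(c) and the inequality $\omega_j \geq \rho\tilde\omega_j$, the left-hand side of (\ref{eq:prob}) is at least $\pi(\eps + \eps^2)$.

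The $L^d$ matrices $A_j$ are unitarily equivalent by translation, and their sum is at most $1$. Lemma~\ref{l:low}(a) thus gives
\[ \tr A_j \leq L^{-d} \operatorname{rank}\Pi \leq C \log^{-2} \tfrac1\eps~. \]
Since $n \leq C L^d$ is bounded by a power of $1/\eps$, the first factor in (\ref{eq:prob}) tends to one. By the choice of $y$, so does the exponential inside the square brackets, uniformly in $(m, \delta)$. In view of Lemma~\ref{l:torus}, we have for $\eps < \eps_0(q)$
\begin{equation}\label{eq:upper}
\nu(\eps) \leq C \left[ \frac{1+q}{1-q} \, \E e^{-y \tilde\omega_0} \right]^m + \exp\{-\eps^{-\frac d2 - 1}\}~.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}] By (\ref{eq:law}), $\Lambda(\eps)$ is bounded away from zero for small $\eps$. The lower bound on $\nu$ follows from (\ref{eq:lower}) and Proposition~\ref{p:clearing}(a) on letting $\eta \to 0$.

For the upper bound, use (\ref{eq:upper}) with the pair from Proposition~\ref{p:clearing}(b). Then $y = \eps^{-1+o(1)}$, and
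\[ \E e^{-y\tilde\omega_0} \leq \P\{\tilde\omega_0 \leq y^{-1} \log^2 y\} + e^{-\log^2 y} = e^{-(1+o(1)) \Lambda(\eps)} \]
in both cases of (\ref{eq:law}). It remains to let $q \to 0$ and $\alpha \to \mu^{d/2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}] The second inequality follows from (\ref{eq:lower}) with $\eta = \frac12$. To prove the first one, take $\delta = \eps \tau^{-1} \log^2 \frac1\eps$, so that $y = \log\frac1\eps$.

Let $f$ be as in (\ref{eq:adm}), and let $S$ be any set for which $V = \sum_{j \notin S} u_j$ satisfies $\langle f, Vf \rangle < \delta$. Then $0 \leq \langle f, H[S] f \rangle \leq 2\delta$ and
\[ \|H[S] f\|^2 \leq 2\tau \langle f, H_0 f\rangle + 2\|U\|_\infty \langle f, V f \rangle \leq C \delta~. \]
By Lemma~\ref{l:basic}(c), $H[S]$ on $\T_L$ has an eigenvalue $\lambda \in [0, C\delta]$. Extend the eigenfunction periodically to $\R^d$ and multiply it by $\theta(x/L)$, where $\theta \in C_c^\infty((-1,2)^d)$ equals one on $[0,1]^d$. The resulting function $\psi$ satisfies $\|(H[S'] - \lambda)\psi\| \leq CL^{-1}\|\psi\|$ for a set $S' \subset \Z^d$ with $|S'| \leq 5^d |S|$. Using Lemma~\ref{l:basic}(b), we conclude that
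\[ 5^d |S| \geq M_* = M(\eps \log^{C} \tfrac1\eps) \]
for a suitable $C$.

Consequently, $(\lceil 5^{-d} M_* \rceil - 1, \delta)$ is admissible, unless $M_* \leq 5^d$, in which case there is nothing to prove. As $\E e^{-y\tilde\omega_0} \to \P\{\omega_0 = 0\} < 1$, the square bracket in (\ref{eq:upper}) is at most $e^{-c}$ if $q$ is small enough. Since $M_* \leq C\eps^{-d/2}$, we obtain $\nu(\eps) \leq C e^{-cM_*}$.
\end{proof}

\subsection{The volume of a clearing}\label{s:clearing}

\paragraph{Proof of Proposition~\ref{p:clearing}(a)} We use the usual two-scale trial function. Fix $z$ and $\varphi$ as in (\ref{eq:mu}), and let $e = \langle \varphi, Q_z(-i\nabla)\varphi \rangle$. Let $w(\xi)$ be the Taylor polynomial of degree one of $v_z(z + \xi)$, and let $p(\xi) = H_0(z+\xi) w(\xi)$. This is a polynomial of degree at most three. The remainder $R(\xi) = w(\xi) - v_z(z+\xi)$ is $O(|\xi|^2)$ in $H^2$, so
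\[ p(\xi) = v_z(z) Q_z(\xi) + H_0(z) R(\xi) + O(|\xi|^3)~. \]
Hence $p$ has no terms of degree less than two. Since $v_z(z)^* H_0(z) = 0$, the quadratic part of $v_z(z)^* p(\xi)$ is $Q_z(\xi)$.

Regard $w(-i\nabla)$ and $p(-i\nabla)$ as differential operators with periodic coefficients, the coefficients standing on the left. Set
\[ \Phi(x) = \eps^{\frac d4} \varphi(\sqrt\eps \, x)~, \qquad f = e^{iz\cdot x} \, w(-i\nabla) \Phi~. \]
Then $f \in H^2(\R^d)$ and $H_0 f = e^{iz\cdot x} p(-i\nabla)\Phi$, as one checks on plane waves. For a periodic locally integrable $F$ and a continuous $G$ of compact support,
\[ \eps^{\frac d2} \int F(x) G(\sqrt\eps \, x) \, dx \longrightarrow \int_{[0,1]^d} F \cdot \int G~. \]
It follows that
\[ \|f\| \to 1~, \qquad \|H_0 f\| = O(\eps)~, \qquad \langle f, H_0 f\rangle = (e + o(1))\eps~. \]
Let $S$ be the set of $j$ for which $\supp u_j$ meets $\supp \Phi$. Then $H[S] f = H_0 f$, and $|S| \leq (|\supp\varphi| + o(1)) \eps^{-d/2}$ because $\supp \varphi$ is compact. Lemma~\ref{l:basic}(c) yields $M((e + \eta)\eps) \leq |S|$ for any fixed $\eta > 0$ and small $\eps$. Therefore $\limsup \eps^{d/2} M(\eps) \leq e^{d/2} |\supp \varphi|$, and we take the infimum over $z$ and $\varphi$. \qed

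\paragraph{Proof of Proposition~\ref{p:clearing}(b)} Suppose that the claim is false. Then along a sequence $\eps \to 0$ there are functions $f$ as in (\ref{eq:adm}) and sets $S$ such that
\begin{equation}\label{eq:contra}
|S| \leq \alpha \eps^{-\frac d2}~, \qquad \sum_{j \notin S} \langle f, u_j f \rangle \to 0~.
\end{equation}
We shall deduce that $\alpha \geq \mu^{d/2}$.

\medskip\noindent
{\em The envelope}: Write $f = \sum_{k \in \Gamma_L} e^{ik\cdot x} f_k(x)$ with $\Z^d$-periodic $f_k$. Choose representatives in $\R^d$ for the points $z \in Z$, and represent the quasi-momenta close to $z$ by points close to this representative. Let
\[ \Phi_z(x) = \sum_{|k - z| \leq \eps^{1/4}} e^{i(k - z)\cdot x} \, v_z(k)^* f_k \in \C^{m_z}~, \qquad \Phi = (\Phi_z)_{z \in Z}~. \]
Each $\Phi_z$ is $L\Z^d$-periodic up to constant phases, so all the integrands below are well defined on $\T_L$. Let $\psi_{z,a}$, $1 \leq a \leq m_z$, be the product of $e^{iz\cdot x}$ with the $a$-th column of $v_z(z)$, and let $f_* = \sum_{z,a} \Phi_{z,a} \psi_{z,a}$.

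By non-degeneracy, the part of $f$ which is ignored in the definition of $\Phi$ lies in the spectral subspace $\{H_0 \geq c\sqrt\eps\}$. Its norm is thus $O(\eps^{1/4})$. Replacing $v_z(k)$ with $v_z(z)$ in the remaining part causes an error of the same order. Hence
\begin{equation}\label{eq:env1}
\|f - f_*\| \to 0~, \qquad \int_{\T_L} |\Phi|^2 \to 1~.
\end{equation}
Write $\bigoplus_z Q_z(\xi) = \sum_{i,l} \xi_i \xi_l Q_{il}$ with Hermitian $Q_{il} = Q_{li}$, and let $\q(\Phi) = \sum_{i,l} \int \langle \partial_i \Phi, Q_{il} \partial_l \Phi \rangle$. By (\ref{eq:Q}) and the bound $Q_z(\xi) \geq c|\xi|^2$, we have $Q_z(\xi) \leq (1 + C\eps^{1/4}) h_z(z + \xi)$ for $|\xi| \leq \eps^{1/4}$. Parseval's identity gives
\begin{equation}\label{eq:env2}
c \int_{\T_L} |\nabla\Phi|^2 \leq \q(\Phi) \leq (1 + o(1)) \eps~.
\end{equation}

\medskip\noindent
{\em The envelope is small outside the clearing}: The functions $\psi_{z,a}$ solve $H_0\psi = 0$, and they are bounded by elliptic regularity. They are linearly independent, since different $z$ correspond to different characters of $\Z^d$. By unique continuation, no non-trivial combination of them is annihilated by $u$. Consequently,
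\begin{equation}\label{eq:uc}
\int u_j \Big| \sum_{z,a} \beta_{z,a} \psi_{z,a} \Big|^2 \geq c |\beta|^2 \quad \text{for every vector $\beta$}~.
\end{equation}
The constant does not depend on $j$, because a translation only multiplies the $\beta_{z,a}$ by phases.

Let $B_j$ be a ball of fixed radius about $j$ which contains $\supp u_j$ and $j + [0,1]^d$. Apply (\ref{eq:uc}) with $\beta$ equal to the mean of $\Phi$ over $B_j$. Together with the Poincar\'e inequality, this gives
\[ \int_{j + [0,1]^d} |\Phi|^2 \leq C \langle f, u_j f \rangle + C \int_{B_j} \left( |f - f_*|^2 + |\nabla\Phi|^2 \right)~. \]
By (\ref{eq:contra})--(\ref{eq:env2}), the sum of the right-hand sides over $j \notin S$ tends to zero.

Now rescale: let $\varphi(x) = \eps^{-d/4}\Phi(x/\sqrt\eps)$, on the torus of side $\ell = L\sqrt\eps \to \infty$. There are a set $\Omega$ with $|\Omega| \leq \alpha$ and positive numbers $\vartheta \to 0$ such that
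\[ \|\varphi\| \to 1~, \qquad \|\nabla\varphi\| \leq C~, \qquad \q(\varphi) \leq 1 + o(1)~, \qquad \int_{\Omega^c} |\varphi|^2 \leq \vartheta~. \]

\medskip\noindent
{\em Truncation}: For a system, truncation may increase the energy, so we select the level by the pigeonhole principle. The number of dyadic values $t \in [\vartheta^{1/4}, \vartheta^{1/8}]$ tends to infinity. We can therefore choose one of them so that
\[ \int_{\{t < |\varphi| < 2t\}} |\nabla\varphi|^2 \to 0~. \]
Let $\theta: \R_+ \to [0,1]$ be smooth, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Set $\varphi_1 = \theta(|\varphi|/t)\varphi$ and $\varphi_2 = \varphi - \varphi_1$. These functions are smooth, and $|\nabla\varphi_1|, |\nabla\varphi_2| \leq C|\nabla\varphi|$. At each point outside $\{t < |\varphi| < 2t\}$, one of the two gradients vanishes. Hence $\q(\varphi) = \q(\varphi_1) + \q(\varphi_2) + o(1)$, and $\q(\varphi_2) \geq 0$ by Parseval's identity. Thus
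\[ \q(\varphi_1) \leq 1 + o(1)~, \qquad \|\varphi_2\|^2 \leq 4t^2\alpha + \vartheta \to 0~, \qquad |\supp\varphi_1| \leq \alpha + \vartheta t^{-2} = \alpha + o(1)~. \]

Finally, take a smooth partition of unity $\sum_i \chi_i^2 = 1$ on the torus, with boundedly many terms, each supported in a cube of side $\ell/2$, and with $|\nabla\chi_i| \leq C/\ell$. For each $i$ and $z$, the $z$-component of $\chi_i\varphi_1$ can be viewed as an element of $C_c^\infty(\R^d \to \C^{m_z})$. By the definition (\ref{eq:mu}),
\[ 1 + o(1) \geq \sum_i \q(\chi_i\varphi_1) \geq \mu \, (\alpha + o(1))^{-\frac2d} \sum_i \|\chi_i\varphi_1\|^2 = \mu \alpha^{-\frac2d} + o(1)~. \]
This contradicts the assumption $\alpha < \mu^{d/2}$. \qed

\subsection{Proof of Theorem~\ref{thm:prob}}\label{s:prob}

Since $\P\{\omega_1 = 1\} \geq q$, we can realise the variables as $\omega_j = \max(\xi_j, \omega_j')$. Here all the $\xi_j$ and $\omega_j'$ are independent, $\xi_j$ is Bernoulli with mean $q$, and the distribution of $\omega_j'$ is obtained from that of $\omega_j$ by removing mass $q$ from the point $1$ and normalising. Let
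\[ X = \sum_j \xi_j A_j~, \qquad Y = \sum_j \omega'_j A_j~, \qquad \eps' = \frac{16\eps}{\sigma q b}~. \]
Let $\mathcal L$ be the span of the eigenvectors of $K + \sigma X$ with eigenvalues $\leq \sigma q b/2$. This subspace is determined by the $\xi_j$. We need one lemma for each round of exposure.

\begin{lemma}\label{l:first} For every $R \geq 1$, one has $\E R^{\dim\mathcal L} \leq \exp\{nR \, e^{-qb/(8r)}\}$.
\end{lemma}

\begin{lemma}\label{l:second} If $h$ is a fixed unit vector with $\langle h, Kh \rangle \leq \eps$, then for every $y > 0$
\[ \P\{\langle h, Yh \rangle \leq \eps'\} \leq \left[ \frac{\E e^{-y\omega_1}}{1-q} \, e^{y\eps'/\delta} \right]^m~. \]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:prob}] Condition on the $\xi_j$. Let $\mathcal G$ be a maximal $\sqrt\eps$-separated subset of
\[ \{h \in \mathcal L \mid \|h\| = 1~, \, \langle h, Kh \rangle \leq \eps\}~. \]
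Comparing volumes in real dimension $2\dim\mathcal L$, we see that $|\mathcal G| \leq (9/\eps)^{\dim\mathcal L}$.

Suppose that the event in (\ref{eq:prob}) occurs, and let $f$ be a unit eigenvector for the least eigenvalue. Since $\omega_j \geq \xi_j$ and $\omega_j \geq \omega_j'$,
\[ \langle f, (K + \sigma X) f \rangle \leq \eps~, \qquad \langle f, Y f \rangle \leq \eps/\sigma~. \]
Decompose $f = f_1 + f_2$, where $f_1 \in \mathcal L$ and $f_2 \perp \mathcal L$. Then
\[ \langle f_1, K f_1 \rangle + \tfrac12 \sigma q b \, \|f_2\|^2 \leq \eps~. \]
As $\eps < \sigma q b/2$, it follows that $f_1 \neq 0$ and that $h_0 = f_1/\|f_1\|$ satisfies
\[ \langle h_0, K h_0 \rangle \leq \eps~, \qquad \|f - h_0\|^2 = 2 - 2\|f_1\| \leq 2\|f_2\|^2 \leq \frac{4\eps}{\sigma q b}~. \]
Choose $h \in \mathcal G$ with $\|h - h_0\| \leq \sqrt\eps$. Since $0 \leq Y \leq 1$ and $\sigma, q, b \leq 1$,
\[ \|Y^{\frac12} h\| \leq \|Y^{\frac12} f\| + \|f - h_0\| + \|h_0 - h\| \leq 4 \sqrt{\frac{\eps}{\sigma q b}} = \sqrt{\eps'}~. \]
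Thus $\langle h, Yh \rangle \leq \eps'$ for some $h \in \mathcal G$. The matrix $Y$ is independent of $\mathcal G$, so we can apply Lemma~\ref{l:second} to each $h \in \mathcal G$ and sum. Averaging over the $\xi_j$ and using Lemma~\ref{l:first} with $R = 9/\eps$, we arrive at (\ref{eq:prob}).
\end{proof}

\paragraph{Proof of Lemma~\ref{l:first}} We use the following case of \cite[Theorem 1.1]{Tropp}. If $X_j$ are independent Hermitian $N \times N$ matrices such that $0 \leq X_j \leq r$ and $\sum_j \E X_j \geq s$, then
\begin{equation}\label{eq:tropp}
\P \Big\{ \lambda_{\min} \Big(\sum_j X_j\Big) \leq \frac s2 \Big\} \leq N (2/e)^{\frac{s}{2r}} \leq N e^{-\frac{s}{8r}}~.
\end{equation}
For $1 \leq k \leq n$ and a Hermitian matrix $A$, let $A^{(k)}$ act on $\bigwedge^k \C^n$ by
\[ A^{(k)} (f_1 \wedge \cdots \wedge f_k) = \sum_{i=1}^k f_1 \wedge \cdots \wedge A f_i \wedge \cdots \wedge f_k~. \]
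The map $A \mapsto A^{(k)}$ is linear, and the eigenvalues of $A^{(k)}$ are the sums of $k$ eigenvalues of $A$ with distinct indices. Hence
\[ 0 \leq A_j^{(k)} \leq \tr A_j \leq r~, \qquad \E X^{(k)} \geq kqb~. \]
Note that the second bound grows with $k$, whereas the first one does not.

If $\dim\mathcal L \geq k$, then, as $K \geq 0$, the $k$ lowest eigenvalues of $X$ are at most $qb/2$. In this case $\lambda_{\min}(X^{(k)}) \leq kqb/2$. Applying (\ref{eq:tropp}) to $X_j = \xi_j A_j^{(k)}$, we find that
\[ \P\{\dim\mathcal L \geq k\} \leq \binom nk e^{-\frac{kqb}{8r}}~. \]
Therefore
\[ \E R^{\dim\mathcal L} \leq \sum_{k=0}^n R^k \binom nk e^{-\frac{kqb}{8r}} = \left(1 + R e^{-\frac{qb}{8r}}\right)^n \leq \exp\left\{nR \, e^{-\frac{qb}{8r}}\right\}~. \qed \]

\paragraph{Proof of Lemma~\ref{l:second}} Let $x_j = \frac m\delta \langle h, A_j h \rangle$. We claim that
\begin{equation}\label{eq:min}
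\sum_j \min(x_j, 1) \geq m~.
\end{equation}
This is clear if the set $S = \{j \mid x_j \geq 1\}$ has at least $m$ elements. Otherwise, (\ref{eq:spread}) gives $\sum_{j \notin S} x_j \geq m$.

The function $\Psi(y) = -\log \E e^{-y\omega_1'}$ is concave and non-decreasing, and $\Psi(0) = 0$. Hence $\Psi(xy) \geq \min(x,1)\Psi(y)$ for $x \geq 0$. By Chebyshev's inequality and (\ref{eq:min}),
\[ \P\{\langle h, Yh \rangle \leq \eps'\} = \P\Big\{\sum_j \omega_j' x_j \leq \frac{m\eps'}{\delta}\Big\} \leq \exp\Big\{\frac{m y \eps'}{\delta} - \sum_j \Psi(x_j y)\Big\} \leq \left[ e^{y\eps'/\delta} \, \E e^{-y\omega_1'} \right]^m~. \]
Finally, $\omega_1 = \omega_1'$ on the event $\{\xi_1 = 0\}$, so $\E e^{-y\omega_1} \geq (1-q) \E e^{-y\omega_1'}$. \qed

\end{document}
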